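\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\indc{{\bf 1}}

\begin{document}

\title[Sparse jamming and the Euler limit]{From sparse jamming to the failure of the Euler limit: an entropy analysis of hard sphere dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler limit of a particle system is usually formulated for all initial data whose relative entropy with respect to a local Gibbs state is $o(N)$. We prove that this statement is false for hard spheres in dimensions two and three, as soon as the radii may vary in an arbitrarily small interval. It fails at fixed density, and in the Boltzmann-Grad scaling whenever the inverse Knudsen number is much larger than $|\log\eps|$, where $\eps$ is the diameter. We also disprove the ergodic hypothesis for the infinite gas of such disks: there are translation invariant stationary states, of arbitrarily small specific relative entropy, which are not mixtures of Gibbs states. For identical disks, the Euler limit fails in the same sense on the round sphere. The mechanism is that a small fraction of the particles can be locked for all times into rigid impermeable walls, at an entropy cost which is only logarithmic per particle.
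\end{abstract}

\maketitle

\section{Introduction to the hydrodynamic limit and statement of the results}

Hilbert's sixth problem asks for a derivation of the equations of fluids from the mechanics of atoms. Two routes have been followed.

The first one goes through the Boltzmann equation, which Lanford \cite{La} derived from hard spheres of diameter $\eps$ for a fraction of the mean free time. Bodineau, Gallagher and Saint-Raymond \cite{BGSR} used an a priori $L^2$ bound with respect to equilibrium to reach long times, and obtained the acoustic and Stokes-Fourier equations in dimension two; see \cite{BGSS} for higher dimensions. Deng, Hani and Ma \cite{DHM1,DHM2} then obtained the nonlinear Boltzmann, Euler and Navier-Stokes-Fourier equations for factorized initial data. In these works the inverse Knudsen number $\alpha$ is at most a power of $\log|\log\eps|$. In a gas of fixed density it is of order $1/\eps$.

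The second route, opened by Morrey \cite{Mo}, goes directly to the Euler equations at fixed density. The reference result is due to Olla, Varadhan and Yau and relies on the relative entropy method \cite{Ya}. We recall it informally, as it will not be used.

\begin{Thm}[\cite{OVY}]\label{ovy}
Consider $N$ particles on a torus, with a smooth, compactly supported, superstable pair potential and a kinetic energy of bounded gradient. Add a weak noise on the velocities which conserves momentum and energy. Assume that the relative entropy of the initial law with respect to a local Gibbs state is $o(N)$. Then the empirical density, momentum and energy converge to the solution of the Euler equations, as long as it is smooth and remains in the one-phase region.
\end{Thm}

The noise serves to establish the \emph{ergodic hypothesis}: a translation invariant stationary state of the infinite system, with finite specific relative entropy, is a mixture of Gibbs states (see also \cite{FFL,LO,Sp}). Proving this hypothesis without noise, and with it the analogue of Theorem~\ref{ovy}, is the standard formulation of the problem at fixed density.

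We show here that both statements are false for hard spheres whose radii range over an arbitrarily small interval. The obstruction is present as soon as $\alpha\gg|\log\eps|$, so it also concerns the first route.

\subsection{Setting of the problem}

\subsubsection{The model}
The domain is the rectangular torus
$$
\T:=\R^2/(\Z\times\sqrt3\,\Z)\quad\hbox{if } d=2\,,\qquad \T:=\R^3/(\Z\times\sqrt3\,\Z\times\Z)\quad\hbox{if } d=3\,.
$$
Particle $i$ has mass $1$, position $x_i$, velocity $v_i$ and radius $\eps r_i$, where
$$
r_i\in I_\eta:=\Big[\frac{1-\eta}2,\frac{1+\eta}2\Big]\,,\qquad 0<\eta\le\frac1{100}\,\cdotp
$$
The particles move freely while they do not touch. When $|x_i-x_j|=\eps(r_i+r_j)$, their velocities become
\begin{equation}\label{collision}
v_i'=v_i-\big((v_i-v_j)\cdot e\big)e\,,\qquad v_j'=v_j+\big((v_i-v_j)\cdot e\big)e\,,\qquad e=\frac{x_i-x_j}{|x_i-x_j|}\,\cdotp
\end{equation}
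This defines a flow for almost every initial datum, which preserves the Lebesgue measure. The classical proof \cite{Al,CIP} does not use the equality of the radii, and allows for fixed reflecting obstacles.

\subsubsection{Local Gibbs states}
Let $f_0(x,v)\ge0$ satisfy $1/2\le\int f_0(x,v)\,dv\le2$. Given $\mu>0$, let $G$ be the law of the Poisson process with intensity
$$
\mu f_0(x,v)\,dx\,dv\,\frac{dr}{\eta}\qquad\hbox{on }\ \T\times\R^d\times I_\eta\,,
$$
conditioned on the absence of overlaps. This is a local Gibbs state when $f_0$ is a local Maxwellian. We set
$$
\alpha:=\mu\eps^{d-1}\qquad\hbox{and assume}\qquad 1\le\alpha\le1/\eps\,.
$$
The number $N$ of particles is then of order $\mu$, and the mean free path is of order $1/\alpha$. The Boltzmann-Grad scaling corresponds to $\alpha\eps\to0$, and fixed density to constant $\alpha\eps$. The relative entropy is denoted by $H(P|G)$, so that $H\big(G(\cdot|\cE)\,|\,G\big)=-\log G(\cE)$.

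\subsubsection{Stationary states of the infinite system}
In the plane we take $\eps=1$. Given an activity $z>0$ and a centered Maxwellian $M_\beta$, let $\pi$ be the Poisson process with intensity $zM_\beta(v)\,dx\,dv\,dr/\eta$. The restriction of a state $\nu$ to a rectangle $\Lambda$ is denoted by $\nu_\Lambda$, and $G_\Lambda$ is $\pi_\Lambda$ conditioned on the absence of overlaps. The specific relative entropy is
$$
\mathfrak s(\nu):=\limsup_{\Lambda\uparrow\R^2}\frac{H(\nu_\Lambda|G_\Lambda)}{|\Lambda|}\qquad\hbox{along squares.}
$$
A \emph{Gibbs state} is a solution of the Dobrushin-Lanford-Ruelle equations, for any activity, temperature, mean velocity and law of the radii.

A \emph{solution} of the infinite dynamics is a countable family of non-overlapping disks which move for all times, freely between binary collisions \eqref{collision}, and such that each bounded region of space-time meets finitely many free flights. A state is \emph{stationary} if it is the law at time $0$ of a random solution whose law is invariant under time shifts.

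\subsection{Statement of the results}

\subsubsection{Hydrodynamic limit}
Let $\Pi$ be the projection on the first two coordinates, and let $\bar v:=\frac1N\sum_iv_i$ be the mean velocity, which is conserved.

\begin{Thm}\label{frozen}
Let $d\in\{2,3\}$. There is an absolute constant $C$ with the following property. For every $h\le1$ such that $\eta h\ge C\eps$, there is an event $\cE$, depending only on the positions and the radii, such that
\begin{equation}\label{cost}
-\log G(\cE)\le C\,\mu\,\frac{|\log\eps|}{\alpha h}\,,
\end{equation}
and such that every trajectory starting in $\cE$ satisfies
\begin{equation}\label{rigid}
\sup_{t\in\R}\ \max_{i\le N}\ \Big|\,\Pi\int_0^t\big(v_i(t')-\bar v\big)\,dt'\Big|\le3h\,.
\end{equation}
\end{Thm}

If $\alpha\gg|\log\eps|$, one can let $h\to0$ while \eqref{cost} remains $o(\mu)$. Whatever its initial velocity field, the gas then moves in the directions of $\Pi$ as a rigid body. Consider for instance the shear flow
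$$
u_0(x):=\sin\big(2\pi x_2/\sqrt3\big)\,e_1
$$
with constant density and temperature. It is a smooth stationary solution of the Euler equations, for any pressure law.

\begin{Cor}\label{euler}
There is $z_0>0$ such that the following holds. Let $f_0(x,v)=M_1(v-u_0(x))$, and let $\eps\to0$ with
$$
\alpha/|\log\eps|\to\infty\,,\qquad\alpha\eps\le z_0\,,\qquad\eta\ge\eps^{1/2}\,.
$$
There are initial laws $P$ such that
\begin{itemize}
\item[(i)] $H(P|G)=o(\mu)$;
\item[(ii)] at time $0$, the empirical measure $\frac1N\sum_i\delta_{(x_i,v_i)}$ and its moments of order at most two in $v$ converge weakly, in probability, to $f_0/|\T|$ and its moments;
\item[(iii)] for every $\varphi\in C^1_c(\R\times\T)$, in probability,
$$
\int\frac1N\sum_i\varphi\big(t,x_i(t)\big)\,\Pi v_i(t)\,dt\longrightarrow0\,.
$$
\end{itemize}
In particular the empirical fields do not converge to the solution of the Euler equations on any time interval.
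\end{Cor}

\begin{Rmk}
The proof of \eqref{rigid} uses only the continuity of the positions, the hard core and the conservation of total momentum. It is therefore unaffected by a conservative noise on the velocities, such as the one in Theorem~{\rm\ref{ovy}}.
\end{Rmk}

Theorem~\ref{frozen} also bears on the kinetic route. Smooth Euler flows are limits, as $\alpha\to\infty$, of solutions of the Boltzmann equation \cite{Ca}. Since $f_0$ is arbitrary, it can be the initial value of such a solution. If the limiting flow is not rigid and $\alpha\gg|\log\eps|$, the conditioned gas does not follow that solution. An extension of \cite{DHM2} to this range, for these spheres, must therefore use more about the initial law than a relative entropy bound $o(N)$.

\subsubsection{Ergodic hypothesis}

\begin{Thm}\label{ergodic}
Let $d=2$. For all $\eta\in(0,1/100]$ and all $z,\beta,\gamma>0$, there is a translation invariant state $\nu$ such that
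\begin{itemize}
\item[(i)] $\nu$ is stationary, and in the corresponding random solution each particle stays in a bounded set for all times;
\item[(ii)] $\mathfrak s(\nu)\le\gamma$, and given the positions and radii the velocities are independent with law $M_\beta$;
\item[(iii)] $\nu$ is not a mixture of Gibbs states.
\end{itemize}
\end{Thm}

\subsubsection{Identical particles}
The freedom in the radii is used only to bend some rows of particles slightly. Positive curvature has the same effect. Consider identical disks moving along the geodesics of the unit sphere of $\R^3$, with the constraint $|x_i-x_j|\ge\eps$, and define $G$ and $\alpha=\mu\eps$ as above.

\begin{Thm}\label{sphere}
Along a sequence $\eps\to0$, there are events $\cE$ with $-\log G(\cE)\le C\mu|\log\eps|/\alpha$ which have the following property. Consider trajectories starting in $\cE$, with $N\eps\to\infty$ and bounded energy per particle. Assume that their empirical density and momentum converge weakly, for each $t\in[0,T]$, to smooth fields $\rho>0$ and $\rho u$. Then the flow of $u$ maps the equator onto a great circle for all $t\in[0,T]$.
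\end{Thm}

No smooth flow has this property unless the normal component of its initial velocity along the equator is of the form $a\cos\theta+b\sin\theta$. The Euler limit thus fails for all other data.

\medskip
Two limitations should be stated plainly. We do not treat identical spheres in flat space. We also say nothing about the unconditioned local Gibbs state, for which the Euler limit remains open. We return to these questions in Section~\ref{open}.

\section{Strategy of the proof}\label{strategy}

From now on, lengths are measured in units of $\eps$. The letters $c,C$ denote positive constants which may change from line to line.

We place a few particles close to a sparse packing which cannot be deformed. The hard core alone then keeps them in place, whatever the other particles do. Sparse packings in which no single disk can move go back to B\"or\"oczky \cite{Bo} (see also \cite{Ka}). Dennis and Corwin \cite{DC} constructed sparse packings of spheres of unequal sizes, and checked numerically that they also resist collective motions. We borrow from \cite{Bo,DC} the idea of a thin bridge whose outer rows are slightly curved. The link between rigidity and positive equilibrium stresses is classical \cite{RW,Co}.

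Our purpose requires three more properties.
\begin{itemize}
\item The rigidity constants must be polynomial in the length of the walls. With exponential constants, the entropy cost would be of the order of the volume.
\item The walls must be impermeable, also in dimension three, and made of nearly equal spheres.
\item In infinite volume, the small gaps between neighbors add up without bound along a wall. We use a hierarchy of walls of finite length, each one held by longer and much tighter ones.
\end{itemize}

\subsection{Rigid packings are locked}
A \emph{packing} is a finite family of balls with disjoint interiors, with centers $p_i$ and radii $\rho_i\in[0.45,0.55]$. A \emph{contact} is a pair $ij$ of tangent balls. Some balls are declared \emph{pinned}, and no two of these are in contact. For a contact $ij$ and a displacement $u=(u_i)$, set
$$
e_{ij}:=\frac{p_i-p_j}{|p_i-p_j|}\,,\qquad g_{ij}(u):=e_{ij}\cdot(u_i-u_j)\,.
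$$

\begin{Def}
Let $M\ge1$. A packing is $M$-rigid if, for every $u$ vanishing on the pinned balls and every $\sigma\ge0$,
$$
g_{ij}(u)\ge-\sigma\ \hbox{ for all contacts}\quad\Longrightarrow\quad\max_i|u_i|\le M\sigma\,.
$$
\end{Def}

\begin{Lem}\label{lock}
Consider an $M$-rigid packing and let $\delta\le(10M)^{-2}$. Let balls of radii $r_i\ge\rho_i-\delta$ move continuously without overlapping, with centers $p_i+u_i(t)$, and assume $|u_i(t)|\le\delta$ at all times for the pinned ones. If $U(t):=\max_i|u_i(t)|$ satisfies $U(0)\le6M\delta$, then $U(t)\le6M\delta$ for all $t$.
\end{Lem}

\begin{proof}
For each contact,
$$
|p_i-p_j|-2\delta\le|p_i-p_j+u_i-u_j|\le|p_i-p_j|+g_{ij}(u)+\frac{|u_i-u_j|^2}{2|p_i-p_j|}\,,
$$
so $g_{ij}(u)\ge-2\delta-3U^2$. Replacing $u_i$ by $0$ on the pinned balls changes $g_{ij}$ by at most $\delta$. Hence $U\le3M(\delta+U^2)$. This excludes the nonempty range $6M\delta<U\le1/(6M)$, and $U$ is continuous.
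\end{proof}

\subsection{How rigidity is proved}
A \emph{stress} assigns a number $\omega_{ij}=\omega_{ji}$ to each contact. It \emph{balances} the ball $i$ if $\sum_j\omega_{ij}e_{ij}=0$. A positive stress turns one-sided bounds into two-sided ones.

\begin{Lem}\label{stress}
Assume that a packing with $m$ contacts has a stress with values in $[\omega_-,\omega_+]\subset(0,\infty)$ which balances every ball that is not pinned. If $u$ vanishes on the pinned balls and $g_{ij}(u)\ge-\sigma$ for all contacts, then $|g_{ij}(u)|\le m\sigma\omega_+/\omega_-$ for all contacts.
\end{Lem}

\begin{proof}
The sum of $\omega_{ij}g_{ij}(u)$ over the contacts equals $\sum_iu_i\cdot\sum_j\omega_{ij}e_{ij}=0$.
\end{proof}

Two-sided bounds propagate along \emph{triangles}, that is, triples of mutually tangent disks.

\begin{Lem}\label{triangles}
Let $T_1,\dots,T_k$ be triangles of a planar packing, each sharing an edge with the next. If $|g_{ij}(u)|\le S$ on all their edges, then $|u_i-\psi(p_i)|\le Ck^2S$ at all their vertices, where $\psi$ is an infinitesimal rigid motion depending only on the values of $u$ on $T_1$.
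\end{Lem}

\begin{proof}
On one triangle, the map sending $u$ to the three numbers $g_{ij}(u)$ has a bounded right inverse, and its kernel consists of the infinitesimal rigid motions. So $u=\psi_l+O(S)$ on $T_l$, for some rigid motion $\psi_l$. The difference $\psi_{l+1}-\psi_l$ is $O(S)$ at both ends of the common edge, hence $O(kS)$ on the whole chain. It remains to sum over $l$.
\end{proof}

\subsection{The entropy cost}
Let $\pi$ be a Poisson process of particles with finite intensity $\lambda$, and let $\cD$ be the event that there is no overlap.

\begin{Lem}\label{price}
Let $Q_1,\dots,Q_m$ be sets of particles, those of $Q_i$ being centered within distance $1/2$ of a point $p_i$. Assume that any choice of one particle in each $Q_i$ is free of overlaps. Let $Y$ be a set of particles containing all those centered within distance $2$ of some $p_i$. Let $\cE_0$ be the event that there is exactly one particle in each $Q_i$ and no other particle in $Y$. Then
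$$
\pi(\cD\cap\cE_0)\ge\pi(\cD)\,e^{-\lambda(Y)}\prod_{i=1}^m\lambda(Q_i)\,.
$$
\end{Lem}

\begin{proof}
We have $\pi(\cE_0)=e^{-\lambda(Y)}\prod_i\lambda(Q_i)$. On $\cE_0$, overlaps can only occur between particles outside $Y$. Their absence is independent of $\cE_0$, and has probability at least $\pi(\cD)$.
\end{proof}

For a ball of a packing we shall take
\begin{equation}\label{Qi}
Q_i(\delta):=\big\{(x,v,r)\ :\ |x-p_i|\le\delta/4\,,\ \ \rho_i-\delta\le r\le\rho_i-\delta/2\big\}\,.
\end{equation}
If $M$ is polynomial in the size of the packing, each locked particle thus costs a logarithm.

\medskip
Section~\ref{walls} constructs a single wall. Section~\ref{periodic} assembles walls periodically and proves Theorem~\ref{frozen} and Corollary~\ref{euler}. Section~\ref{hierarchy} constructs the hierarchy, and Theorem~\ref{ergodic} is deduced in Section~\ref{end}. Theorem~\ref{sphere} is proved in Appendix~\ref{appsphere}.

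\section{Construction of thin walls}\label{walls}

A straight row of disks under compression buckles. We start from three rows of the triangular lattice and change the radii slightly, so that the two outer rows become arches pressing on the middle one. Throughout this section $n$ is a large integer. A disk and its center are denoted by the same letter.

\subsection{The curved strip}

\begin{Prop}\label{strip}
There is a packing of disks $B_0,\dots,B_n$ and $A_1^\pm,\dots,A_n^\pm$, symmetric with respect to the lines $x_2=0$ and $x_1=n/2$, with the following properties.
\begin{itemize}
\item[(a)] The radii are $1/2+O(n^{-3})$. The centers of $B_j$ and $A_j^\pm$ are within $O(n^{-2})$ of the lattice points $(j,0)$ and $(j-\frac12,\pm\frac{\sqrt3}2)$. Two disks are tangent whenever the corresponding lattice points are at distance $1$.
\item[(b)] The angle of the triangle $B_1B_0A_1^+$ at $B_0$ is $\pi/3$.
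\item[(c)] For $2\le j\le n-1$, the angles at $A_j^+$ of the three triangles containing it add up to $\pi+\kappa_j$, with $n^{-5}\le\kappa_j\le Cn^{-4}$.
\end{itemize}
\end{Prop}

\begin{proof}
As usual for circle packings \cite{St}, the radii are found from conditions on sums of angles. In a triangle of disks with radii $\rho_l=\frac12e^{w_l}$, $l=0,1,2$, the angle $\theta$ at the disk $0$ satisfies $\tan^2(\theta/2)=\rho_1\rho_2/\big(\rho_0(\rho_0+\rho_1+\rho_2)\big)$. Hence
\begin{equation}\label{angle}
\theta=\frac\pi3+\frac{w_1+w_2-2w_0}{2\sqrt3}+O(|w|^2)\,.
\end{equation}
Give $A_j^\pm$ the radius $\frac12\exp(n^{-5}a_j)$ and $B_j$ the radius $\frac12\exp(n^{-5}b_j)$. We require that the three upper triangles at $B_j$ have total angle $\pi$ for $1\le j\le n-1$, and that the upper triangle has angle $\pi/3$ at $B_0$ and at $B_n$. By \eqref{angle}, the linearized conditions are
\begin{equation}\label{linear}
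\begin{aligned}
&b_{j-1}+b_{j+1}+2a_j+2a_{j+1}-6b_j=0\qquad(1\le j\le n-1)\,,\\
&b_1+a_1-2b_0=0\,,\qquad b_{n-1}+a_n-2b_n=0\,.
\end{aligned}
\end{equation}
The linear part of $\kappa_j$ is $n^{-5}k_j/(2\sqrt3)$, with
$$
k_j:=a_{j-1}+a_{j+1}+2b_{j-1}+2b_j-6a_j\,.
$$

Start from
$$
a_j=\Big(j-\frac{n+1}2\Big)^2\,,\qquad b_j=\Big(j-\frac n2\Big)^2+\frac34\,\cdotp
$$
Then the first line of \eqref{linear} holds, $k_j=6$, and $b_1+a_1-2b_0=(1-3n)/2$. Now add $\zeta:=(3n-1)/10$ to $a_1$ and $a_n$, and subtract $2\zeta$ from $b_0$ and $b_n$. The first line of \eqref{linear} is preserved, the second one now holds, and $6\le k_j\le Cn$.

These choices solve the nonlinear conditions up to $O(n^{-6})$, because the logarithmic radii are $O(n^{-3})$. We keep the $a_j$ and correct the $b_j$. The matrix acting on $b$ in \eqref{linear} is diagonally dominant, and its inverse has norm at most $1$ on $\ell^\infty$. The contraction principle in $\ell^\infty$ therefore gives an exact solution, in which each $n^{-5}b_j$ is modified by $O(n^{-6})$. It is locally unique, hence invariant under $j\mapsto n-j$. By \eqref{angle}, $\kappa_j=n^{-5}k_j/(2\sqrt3)+O(n^{-6})$, which gives (c).

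Place the disks $B_j$ on the axis $x_2=0$, consecutively tangent and symmetrically about $x_1=n/2$. Place $A_j^\pm$ tangent to $B_{j-1}$ and $B_j$. The angle condition at $B_j$ says that $A_j^\pm$ is tangent to $A_{j+1}^\pm$. Properties (a) and (b) follow.
\end{proof}

\subsection{Stresses in the strip}

\begin{Lem}\label{forces}
Let $q,\omega_0\in[0,1]$. There is a stress on the contacts of the strip other than $A_1^\pm B_0$ and $A_n^\pm B_n$, having the symmetries of the strip, which balances $A_2^\pm,\dots,A_{n-1}^\pm$ and $B_1,\dots,B_{n-1}$, and which is
\begin{itemize}
\item equal to $1$ on all the contacts $A_j^\pm A_{j+1}^\pm$;
\item equal to $q$ on $A_1^\pm B_1$ and $A_n^\pm B_{n-1}$, and to $\omega_0$ on $B_0B_1$ and $B_{n-1}B_n$;
\item between $cn^{-5}$ and $Cn^{-4}$ on $A_j^\pm B_{j-1}$ and $A_j^\pm B_j$, for $2\le j\le n-1$;
\item equal to $\omega_0+q+o(1)$ on $B_jB_{j+1}$, for $1\le j\le n-2$.
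\end{itemize}
\end{Lem}

\begin{proof}
Let $2\le j\le n-1$. By Proposition~\ref{strip}(c), the unit forces exerted on $A_j^+$ by its two neighbors in the row have a resultant of length $2\sin(\kappa_j/2)$. It points into the strip, along the bisector of the angle $\pi+\kappa_j$. This bisector lies between the directions of $B_{j-1}$ and $B_j$, at an angle $\pi/6+o(1)$ from each. So $A_j^+$ is balanced by two positive stresses, equal to $(1+o(1))\kappa_j/\sqrt3$. We use the same values for $A_j^-$.

The vertical forces on $B_j$ cancel by symmetry. The horizontal balance of $B_1,\dots,B_{n-2}$ determines successively the stresses on $B_1B_2,\dots,B_{n-2}B_{n-1}$. The first one is $\omega_0+q+o(1)$, and consecutive ones differ by $O(n^{-4})$. The forces exerted on the group $B_1,\dots,B_{n-1}$ by the other disks sum to zero by symmetry, so $B_{n-1}$ is balanced too.
\end{proof}

\subsection{A wall between four anchors}\label{anchored}
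Let $s,s'\in[0.999,1]$. We call \emph{wall} with parameters $(n,s)$ the strip dilated by $s$, with $B_0$ and $B_n$ removed. Its \emph{axis} is the segment $[0,sn]\times\{0\}$. Its \emph{anchors} are the four disks of radius $s'/2$ centered at
\begin{equation}\label{anchors}
(-b,\pm s')\,,\qquad(sn+b,\pm s')\,,
\end{equation}
where $b>0$ is chosen so that they are tangent to $A_1^\pm$ and $A_n^\pm$ respectively.

The unit vector from the upper left anchor to $A_1^+$ is $(\cos\theta,-\sin\theta)$. Up to errors smaller than $0.01$, we have $\sin\theta\simeq1-\sqrt3/2\simeq0.13$ and $b\simeq\cos\theta-1/2\simeq0.49$.

\begin{Prop}\label{wall}
A wall together with its four anchors, which are pinned, is $n^9$-rigid.
\end{Prop}

\begin{proof}
The direction $(\cos\theta,-\sin\theta)$ lies strictly between the directions from $A_1^+$ to $A_2^+$ and from $A_1^+$ to $B_1$, uniformly in $n$. Given the stress $1$ on $A_1^+A_2^+$, the disk $A_1^+$ is therefore balanced by a stress in $[1,2]$ on its contact with the anchor and a stress $q\in[0.1,0.3]$ on $A_1^+B_1$. We do the same at the three other end disks, and apply Lemma~\ref{forces} with this $q$ and with $\omega_0=0$. This gives a stress with values in $[cn^{-5},C]$ which balances every disk of the wall.

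Let $u$ vanish on the anchors and satisfy $g_{ij}(u)\ge-\sigma$. Lemma~\ref{stress} gives $|g_{ij}(u)|\le Cn^6\sigma$. Lemma~\ref{triangles} then gives $u=\psi+O(n^8\sigma)$ on the wall, for some infinitesimal rigid motion $\psi$.

The component of $\psi$ along a straight line is constant on that line. It is therefore $O(n^8\sigma)$ on each of the four lines joining an anchor to its end disk. The two left lines cross at the angle $2\theta$, at a point within bounded distance of the left end. So $\psi=O(n^8\sigma)$ at that point. The same holds near the right end, and thus $\psi=O(n^8\sigma)$ on the whole wall.
\end{proof}

\section{Periodic scaffolds and failure of the Euler limit}\label{periodic}

Set $L:=1/\eps$, so that the torus is now $L\T$. With $h$ as in Theorem~\ref{frozen}, define
$$
\ell:=\frac L{\sqrt3\,\lceil1/h\rceil}\,,\qquad n:=\lfloor\ell\rfloor\,,\qquad s:=\frac\ell n=1+O(1/n)\,.
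$$
By the assumption $\eta h\ge C\eps$, the product $n\eta$ is as large as we need. Let $\Gamma$ be the regular honeycomb graph with edges of length $\ell$, one family of which is parallel to $e_2$. It has the periods $\sqrt3\,\ell e_1$ and $3\ell e_2$, so it is defined on the two-dimensional torus.

\begin{Prop}\label{scaffold}
There is a packing of $L\T$, with at most $CL^{d-1}/h$ balls and radii in $[\frac12-\frac\eta3,\frac12+\frac\eta3]$, which is $L^C$-rigid when one ball is pinned. Moreover, every point $x$ such that $\Pi x\in\Gamma$ is within distance $0.97$ of the center of a ball.
\end{Prop}

\subsection{Proof of Proposition \ref{scaffold} in dimension two}
On each edge of $\Gamma$, put a dilated copy of the strip with $B_0$ and $B_n$ centered at the endpoints. The three copies meeting at a vertex share the disk $B_0$. By Proposition~\ref{strip}(b), two adjacent copies also share a disk $A_1$, centered on the bisector of their edges. Their other disks lie on opposite sides of this bisector, at distance at least $\sqrt3/2-o(1)$ from it. We thus obtain a packing with $O(L^2/\ell)=O(L/h)$ disks. Its radii are $s/2+O(n^{-3})$, and its centers are within $O(n^{-2})$ of the points of a triangular lattice of spacing $s$. The disks $B_j$ cover $\Gamma$.

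In each strip, use the stress of Lemma~\ref{forces} with $q=1/2$ and $\omega_0=1$. A shared disk $A_1$ is pushed by two disks $A_2$ and two disks $B_1$. By symmetry the resultant is carried by the bisector, and its component towards $B_0$ is $1-q+o(1)$. It is balanced by a stress $1/2+o(1)$ on $A_1B_0$. The disk $B_0$ is balanced by the threefold symmetry. All disks are now balanced by a stress with values in $[cn^{-5},C]$.

Let $g_{ij}(u)\ge-\sigma$ for all contacts. Lemma~\ref{stress} gives $|g_{ij}(u)|\le L^C\sigma$. Lift $u$ to a periodic displacement in the plane. Two triangles at distance $O(L)$ are joined by a chain of $O(L)$ triangles. By Lemma~\ref{triangles}, $u=\psi+O(L^C\sigma)$ on a region containing two periods in each direction. Periodicity forces the rotation part of $\psi$ to be $O(L^C\sigma)$. So $u$ is constant up to $L^C\sigma$, which is the required rigidity.

\subsection{Proof of Proposition \ref{scaffold} in dimension three}
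Stack copies of the planar packing at the heights $mH$, $m\in\Z/J\Z$, where $H=L/J$ and $J$ is \emph{odd}. We shall separate the layers by additional balls, as in the hexagonal close packing.

The triangles of the lattice form two classes under translation. Let $\mathcal T$ be the set of triangles of the planar packing in one of these classes. In each strip, up to exchanging the signs, they are the triangles $B_{j-1}B_jA_j^+$ and $A_j^-A_{j+1}^-B_j$. They cover all the disks, and two of them at distance $O(L)$ are joined by $O(L)$ triangles of $\mathcal T$, each sharing a vertex with the next.

For $T\in\mathcal T$, solve the three equations
$$
|y_T-p_i|^2+H^2/4=(\rho_T+\rho_i)^2\,,\qquad i\in T\,,
$$
for $y_T\in\R^2$ and $\rho_T$. For a lattice triangle of equal disks, a nondegenerate solution is given by the centroid and the radius $\rho_*:=(s^2/3+H^2/4)^{1/2}-s/2$. The actual solution differs from it by $O(n^{-2})$. The admissible values of $H$ near $\sqrt{8/3}$ are $O(1/L)$ apart, so we can choose $J$ such that $\rho_*=1/2-\eta/4+O(1/L)$.

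For each $T$ and $m$, add the ball of radius $\rho_T$ centered at $(y_T,(m+\frac12)H)$. It touches three balls below it and three above, and is at distance about $\sqrt2$ or more from the other balls of the layers. The centers of two added balls are at distance at least $s-O(n^{-2})$, which exceeds the sum of their radii. We therefore have a packing with $O(L^2/h)$ balls. A point $x$ with $\Pi x\in\Gamma$ is within distance $(s^2/4+H^2/4)^{1/2}+o(1)<0.97$ of the center of some $B_j$.

Let $g_{ij}(u)\ge-\sigma$ for all contacts, and write $X\approx X'$ for $|X-X'|\le L^C\sigma$. The contacts inside a layer involve only the horizontal displacements. By the planar case, these are $\approx\xi_m$ in layer $m$, for some $\xi_m\in\R^2$. Let $w_m(i)$ be the vertical displacements in layer $m$, and let $(V,W)\in\R^2\times\R$ be the displacement of the ball added above $T$ in that layer. Its six contacts give, for $i\in T$,
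\begin{equation}\label{six}
\begin{aligned}
(y_T-p_i)\cdot(V-\xi_m)+\tfrac H2\big(W-w_m(i)\big)&\ge-L^C\sigma\,,\\
(y_T-p_i)\cdot(V-\xi_{m+1})+\tfrac H2\big(w_{m+1}(i)-W\big)&\ge-L^C\sigma\,.
\end{aligned}
\end{equation}
Multiply the left-hand sides by the barycentric coordinates of $y_T$, which are close to $1/3$, and sum over both lines, over $i\in T$ and over $m$. The result is zero. Hence every left-hand side in \eqref{six} is $\approx0$.

Let $\phi_{m,T}$ be the affine interpolation of $w_m$ on $T$. We have obtained
\begin{equation}\label{layers}
\phi_{m,T}(y_T)\approx\phi_{m+1,T}(y_T)\,,\qquad\nabla\phi_{m,T}+\nabla\phi_{m+1,T}\approx\frac2H(\xi_m-\xi_{m+1})\,.
\end{equation}
Since $J$ is odd, an alternating sum of the second relation over $J$ consecutive layers gives $\nabla\phi_{m,T}\approx\gamma_m$, with $\gamma_m$ independent of $T$. Following chains in $\mathcal T$, we find that $w_m(i)-\gamma_m\cdot p_i$ is $\approx$ constant over two periods of the lifted layer. Periodicity yields $\gamma_m\approx0$, so $w_m$ is $\approx$ constant. By \eqref{layers}, this constant and $\xi_m$ are $\approx$ independent of $m$. Finally \eqref{six} gives the same displacement to the added balls. This proves the rigidity. \qed

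\subsection{Proof of Theorem \ref{frozen}}
Let $M=L^C$ be the constant of Proposition~\ref{scaffold}, with $C\ge1$, and let $\delta:=(10M)^{-2}$. Let $\cE$ be the event that each set $Q_i(\delta)$ of \eqref{Qi} contains a particle. The radii in $Q_i(\delta)$ belong to $I_\eta$.

In the present units, the spatial intensity of the Poisson process is of order $\mu\eps^d\in[\eps,1]$. So $\lambda(Q_i(\delta))\ge c\,\eps\delta^{d+1}\ge\eps^C$, and we can take $\lambda(Y)\le CL^{d-1}/h$ in Lemma~\ref{price}. That lemma gives
$$
-\log G(\cE)\le\frac{CL^{d-1}}h|\log\eps|\,,
$$
which is \eqref{cost} since $L^{d-1}=\mu/\alpha$.

Consider a trajectory starting in $\cE$, in the translating frame in which the particle associated with the pinned ball stays at the center of that ball. By Lemma~\ref{lock}, each particle of the scaffold remains within $6M\delta<0.01$ of its reference position. Two centers are always at distance at least $1-\eta\ge0.99$. By the last statement of Proposition~\ref{scaffold}, the projection $\Pi x_i$ of any other particle never meets $\Gamma$, so it stays in one hexagon.

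In this frame the projected displacement of every particle is therefore at most $2\ell$. The same holds for the average of these displacements. The difference of the two is at most $4\ell\le3hL$, which is \eqref{rigid}. \qed

\subsection{Proof of Corollary \ref{euler}}
We return to macroscopic units. Apply Theorem~\ref{frozen} with
$$
h:=\max\big((|\log\eps|/\alpha)^{1/2},\eps^{1/4}\big)\to0\,,
$$
and set $P:=G(\cdot|\cE)$. Then (i) follows from \eqref{cost}.

Under $G$, the positions form a translation invariant hard sphere gas. If $z_0$ is small, its mean number of particles is at least $c\mu$ and its cluster expansion converges \cite{Ru,PU}. More precisely, for $|\varphi|\le1$ the function $\xi\mapsto\log\mathbb E_G\exp\big(\xi\sum_i\varphi(x_i)\big)$ is analytic and bounded by $C\mu$ on the complex unit disk. By the inequalities of Cauchy and Chebyshev, $\mu^{-1}\sum_i\varphi(x_i)$ deviates from its mean by a fixed amount with probability at most $2e^{-c\mu}$. Since $G(\cE)=e^{-o(\mu)}$, the empirical density converges under $P$ to the uniform one. Under $P$ the vectors $v_i-u_0(x_i)$ are independent standard Gaussian variables, independent of the positions. This gives (ii), and in particular $\bar v\to0$.

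Let $y_i(t):=\Pi\int_0^t(v_i-\bar v)\,dt'$. An integration by parts and \eqref{rigid} give
$$
\Big|\int\varphi(t,x_i)\,\Pi(v_i-\bar v)\,dt\Big|=\Big|\int(\partial_t\varphi+v_i\cdot\nabla_x\varphi)\,y_i\,dt\Big|\le C_\varphi\,h\int_{-T}^T(1+|v_i|)\,dt\,,
$$
where $\varphi$ is supported in $|t|\le T$. Averaging over $i$ and using the conservation of energy, we obtain (iii). \qed

\section{A hierarchy of walls}\label{hierarchy}

In this section and the next one, $d=2$ and constants may depend on $z$ and $\beta$. We fix an integer $n_0$, large compared with $1/\eta$.

\subsection{Geometry of the cells}
A wall of \emph{level} $k\ge1$ will have parameters $(n_k,s_k)$, and its anchors will be defined with $s'=s_{k+1}$. With $b=b_k$ as in \eqref{anchors}, its \emph{span} is
$$
D_k:=s_kn_k+2b_k+\sqrt3\,s_{k+1}\,.
$$
Set $D_0:=n_0$, $s_1:=1$ and $n_1:=n_0^{10}$. For $k\ge2$, set
\begin{equation}\label{recursion}
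s_k:=\frac{D_{k-2}}{\lceil D_{k-2}\rceil}\,,\qquad n_k:=5+q_k\lceil D_{k-2}\rceil\,,
\end{equation}
where the integer $q_k$ is chosen so that $n_{k-1}^{10}\le n_k\le2n_{k-1}^{10}$. This recursion is well defined, since $D_{k-2}$ involves only $n_{k-2}$, $s_{k-2}$ and $s_{k-1}$. It gives $1-C/n_0\le s_k\le1$.

\begin{Def}[Cells]
A cell of order $k$ is a congruent copy of the rectangle $[0,s_kn_k]\times[0,D_{k-1}]$. Its two long sides are the axes of two walls of level $k$, called its side walls.

A cell of order $1$ is empty. A cell of order $k\ge2$ contains $q_k+1$ walls of level $k-1$. They are perpendicular to the side walls and centered between them, at the abscissas
$$
\tfrac52s_k+iD_{k-2}\,,\qquad0\le i\le q_k\,.
$$
Two consecutive ones are the side walls of a cell of order $k-1$. The contents of the cell consist of these walls and of the contents of these smaller cells.
\end{Def}

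By \eqref{recursion}, the above abscissas are of the form $s_k(j-\frac12)$ with $3\le j\le n_k-2$. By the definition of the span and Proposition~\ref{strip}(a), we deduce the key property of the construction:
\begin{equation}\label{match}
\begin{gathered}
\hbox{each anchor of a wall of level $k-1$ coincides with a disk of a side wall,}\\
\hbox{up to an error $O(n_k^{-2})$ on its center and its radius.}
\end{gathered}
\end{equation}

Apart from the pairs formed by an end disk and its anchor, two disks of different walls have centers at distance at least $1.2$. Indeed, for a wall and a side wall of its cell, the next smallest distance is about $(\cos^2\theta+3/4)^{1/2}\simeq1.3$. For the remaining pairs, we use that the contents of a cell are at distance at least $1.6$ from its boundary, and that no disk is centered in a cell besides its contents and its side walls.

Fix a cell $R_K$ of order $K$. The smaller cells in a cell of order $k$ cover all of it except for margins of width at most $3$. This has the following consequences for $1\le k<K$.
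\begin{itemize}
\item[(G1)] The number of disks of level $k$ in $R_K$ is at most $C|R_K|/n_{k-1}$.
\item[(G2)] For $j\ge1$, the points lying in a cell of order $k$ at distance at least $j$ from its boundary fill a fraction at least $1-Cj/n_{k-1}$ of $R_K$.
\item[(G3)] Every point of $R_K$ is within distance $n_0/2+5$ of a disk of its contents or of its side walls.
\end{itemize}

\subsection{An invariant measure in finite volume}
Consider hard disks centered in $R_K$. The centers are reflected at $\partial R_K$, and the two side walls of $R_K$ are fixed obstacles. Set
$$
\delta_k:=n_k^{-19}\,,\qquad\tau_k:=6n_k^9\delta_k\,.
$$
For a disk $(p_i,\rho_i)$ of level $k<K$, let $\widetilde Q_i$ be the set of particles with $|x-p_i|\le\tau_k$ and $\rho_i-\delta_k\le r\le\rho_i-\delta_k/2$. It contains $Q_i:=Q_i(\delta_k)$. Let $\cA_K$ be the event that the particles overlap neither each other nor the obstacles, and that each $\widetilde Q_i$ contains a particle. We define
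$$
P_K:=\pi_{R_K}(\,\cdot\,|\cA_K)\,.
$$
By \eqref{match}, a particle of level $k+1$ in its set $\widetilde Q_i$ (or an obstacle, if $k+1=K$) which serves as an anchor differs from the exact anchor, in center and in radius, by at most
\begin{equation}\label{tight}
Cn_{k+1}^{-2}\le Cn_k^{-20}\le\delta_k/10\,.
\end{equation}

\begin{Prop}\label{finite}
The measure $P_K$ has the following properties.
\begin{itemize}
\item[(i)] It is invariant under the flow. A particle which visits a cell of order $k<K$ has a trajectory of diameter at most $Cn_k$.
\item[(ii)] $H(P_K|\pi_{R_K})\le-\log\pi_{R_K}(\cD)+C|R_K|\,n_0^{-1}\log n_0$.
\item[(iii)] In a cell of order $k<K$, at distance more than $1$ from its boundary, $P_K$ has a density with respect to $\pi$ bounded by a constant $C_k$ independent of $K$.
\end{itemize}
\end{Prop}

\begin{proof}
(i) The Poisson measure restricted to configurations without overlap is invariant. It is therefore enough to show that $\cA_K$ is invariant. We prove, by downward induction on $k$, that the particles of level $k$ stay in their sets $\widetilde Q_i$ for all times. If this holds at level $k+1$, or if $k+1=K$, then by \eqref{tight} the anchors of each wall of level $k$ satisfy the assumptions of Lemma~\ref{lock} with $\delta=\delta_k$. By Proposition~\ref{wall}, that lemma applies with $M=n_k^9$, and it bounds the displacements by $\tau_k$.

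A cell of order $k<K$ is enclosed by a closed chain of almost tangent disks. This chain is made of the far rows of its two side walls, and of the two rows of level $k+1$ on which they are anchored. No other center can cross the polygon joining the centers of the chain. This proves the bound on the diameter.

(ii) By \eqref{tight}, any choice of one particle in each $Q_i$ is free of overlaps, also with the obstacles. Apply Lemma~\ref{price}, with $Y$ the set of particles centered within distance $2$ of a disk of any level $k\le K$. We have $\lambda(Q_i)\ge c\,\delta_k^3$ at level $k$. By (G1),
$$
-\log\pi_{R_K}(\cA_K)\le-\log\pi_{R_K}(\cD)+C|R_K|\sum_{k=1}^K\frac{\log n_k}{n_{k-1}}\,\cdotp
$$
The last sum is at most $Cn_0^{-1}\log n_0$, since $n_k\le2n_{k-1}^{10}$.

(iii) Let $R$ be the cell. Let $Y'$ be the set of particles centered in $R$ which do not belong to a set $\widetilde Q_i$ of its side walls. Fix a configuration outside $Y'$ which is compatible with $\cA_K$. Consider the event that there is one particle in each set $Q_i$ of the contents of $R$, and no other particle in $Y'$. It implies $\cA_K$, by \eqref{tight} and because the contents are at distance at least $1.6$ from $\partial R$. Its Poisson probability is a number $c_k>0$ which depends neither on $K$ nor on the configuration outside $Y'$. The conditional density of $P_K$ in $Y'$ is thus at most $1/c_k$.
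\end{proof}

\section{End of the proof of Theorem \ref{ergodic}, and open problems}\label{end}

\subsection{Proof of Theorem \ref{ergodic}}
Let $R_K'$ be the set of points of $R_K$ at distance at least $\sqrt{n_{K-1}}$ from its boundary, so that $|R_K'|/|R_K|\to1$. Choose an independent origin $y$ uniformly in $R_K'$, and let $\nu^K$ be the law of the configuration with law $P_K$ seen from $y$.

\medskip
{\bf Step 1.} {\it The limiting state and its entropy.}
The limit
$$
p:=-\lim\frac1{|\Lambda|}\log\pi_\Lambda(\cD)
$$
exists along rectangles whose two sides tend to infinity; this is the existence of the pressure \cite{Ru}. Relative entropy is convex, and it is superadditive over disjoint regions when the reference measure is Poisson. For a fixed square $\Lambda$ and large $K$, it follows that
$$
H(\nu^K_\Lambda|\pi_\Lambda)\le\frac1{|R_K'|}\int_{R_K'}H\big((P_K)_{y+\Lambda}|\pi_{y+\Lambda}\big)\,dy\le\frac{|\Lambda|}{|R_K'|}H(P_K|\pi_{R_K})\,.
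$$
By Proposition~\ref{finite}(ii), the right-hand side is at most $|\Lambda|\big(p+Cn_0^{-1}\log n_0+o(1)\big)$.

The densities of $\nu^K_\Lambda$ are therefore uniformly integrable. Along a subsequence they converge weakly in $L^1(\pi_\Lambda)$ for every $\Lambda$, and this defines a state $\nu$ without overlaps. It is translation invariant, because both sides of $R_K'$ tend to infinity. The densities do not depend on the velocities. By lower semicontinuity,
$$
H(\nu_\Lambda|G_\Lambda)=H(\nu_\Lambda|\pi_\Lambda)+\log\pi_\Lambda(\cD)\le|\Lambda|\big(p+Cn_0^{-1}\log n_0\big)+\log\pi_\Lambda(\cD)\,.
$$
Hence $\mathfrak s(\nu)\le Cn_0^{-1}\log n_0$, which is at most $\gamma$ for $n_0$ large. This proves (ii).

\medskip
{\bf Step 2.} {\it The state is not a mixture of Gibbs states.}
By (G3), the disk $\Delta$ of radius $n_0$ around the origin contains the center of a particle, $\nu$-almost surely. In a Gibbs state of activity $z'$, the conditional probability that $\Delta$ is empty, given the configuration outside, is at least $e^{-z'|\Delta|}$. Every mixture of Gibbs states thus gives positive probability to this event. This proves (iii).

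\medskip
{\bf Step 3.} {\it Stationarity.}
Consider the stationary trajectories issued from $P_K$, seen from $y$, in the space-time cube $\Omega_j:=[-j,j]^3$. Let $k(j)$ be the smallest $k<K$ such that $y$ lies in a cell of order $k$, at distance at least $2j+10$ from its boundary (and $k(j):=K$ if there is none). By (G2), $k(j)$ is tight as $K\to\infty$.

Given $y$ such that $k(j)=k<K$, Proposition~\ref{finite}(i) and (iii) bound the correlation functions near $\Omega_j$, at each time, by $C_k$ times those of $\pi$. We deduce two bounds, with constants independent of $K$.
\begin{itemize}
\item The expected sum of $1+|v|$ over the free flights meeting $\Omega_j$ is at most $C_{j,k}$.
\item For $a\le1$, the expected number of collisions in $\Omega_j$ at which a third disk is within distance $a$ of touching one of the two partners is at most $C_{j,k}\,a$.
\end{itemize}
Indeed, a flight meeting $\Omega_j$ is present at time $-j$, or enters through the lateral boundary, or starts with a collision in $\Omega_j$. Sample the trajectory at the multiples of a time step $\tau$. For small $\tau$, each entrance and each collision is predicted by free transport from the preceding sample. By the bounds on the first three correlation functions, the expected weighted number of events predicted from one sample is $O(\tau)$. It is $O(\tau a)$ under the condition on a third disk. Both bounds follow from Fatou's lemma as $\tau\to0$.

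By the first bound, the trajectories in $\Omega_j$ consist of a tight number of segments with tight speeds. By a diagonal extraction and Skorokhod's theorem, we may assume that they converge almost surely, segment by segment, and that the $k(j)$ converge as well.

The flight which follows a collision cannot end before one of the two partners has met a third disk. By the second bound and the tightness of the speeds, the durations of the flights starting in $\Omega_j$ are thus bounded below in probability, and the limiting collisions are binary. The absence of overlaps and the rule \eqref{collision} pass to the limit. By Proposition~\ref{finite}(i), each limiting trajectory which meets $\Omega_j$ has diameter at most $Cn_{k(j)}$; in particular it is defined for all times.

The limit is therefore a random solution with bounded trajectories, and its law is invariant under time shifts. Almost surely no collision occurs at time $0$, so its law at that time is $\nu$. This proves (i) and concludes the proof of Theorem~\ref{ergodic}. \qed

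\subsection{Open problems}\label{open}

\leavevmode

\medskip
{\it Identical spheres in flat space.}
The lemmas of Section~\ref{strategy} reduce this case to a question of geometry: find packings of congruent balls with impermeable walls, with $m$ balls and rigidity constant $M$, such that $m\log M$ is negligible with respect to the volume. This is a quantitative form of the problem of the sparsest jammed packing \cite{TS}. We do not know such packings.

\medskip
{\it The local Gibbs state itself.}
A scaffold cannot be dismantled, so by reversibility it cannot form spontaneously. Our results therefore do not suggest that the Euler limit fails for $G$. They show that a proof has to distinguish $G$ from its restrictions to events of probability $e^{-o(N)}$. We do not know whether the relative entropy formulation is valid for $1\ll\alpha\ll|\log\eps|$.

\medskip
{\it The right ergodic hypothesis.}
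The walls of high level are held by very frequent collisions, and our construction gives no bound on the mean collisional pressure of $\nu$. The ergodic hypothesis may still hold for states in which this pressure is finite. To use such a statement in the hydrodynamic limit, one would need a control of the collisional transfer of momentum which the entropy does not provide. Theorem~\ref{ergodic} also remains to be proved in dimension three.

\medskip
{\it Small perturbations.}
A perturbation of equilibrium of amplitude $\delta$ has relative entropy of order $\delta^2N$. By \eqref{cost}, a scaffold is negligible on this scale when $\delta^2\alpha\gg|\log\eps|$. This covers part of the acoustic regime, but not the viscous scaling $\delta\le1/\alpha$. Whether the Stokes-Fourier and Navier-Stokes-Fourier limits are stable under perturbations of relative entropy $o(\delta^2N)$ is open.

\appendix

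\section{Identical disks on the sphere}\label{appsphere}

We prove Theorem~\ref{sphere}. The wall is now the classical antiprism with unit edges,
$$
p_k:=\big(a\cos(k\pi/n),\ a\sin(k\pi/n),\ (-1)^kb\big)\,,\qquad k\in\Z/2n\Z\,,
$$
where $2a\sin(\pi/n)=1$ and $4a^2\sin^2(\pi/2n)+4b^2=1$. It is inscribed in the sphere of radius $R=(a^2+b^2)^{1/2}\sim n/2\pi$. We take $\delta:=n^{-13}$ and $\eps:=(1-\delta)/R$, and dilate the unit sphere by $R$, so that the constraint becomes $|x_i-x_j|\ge1-\delta$.

Let $\cE$ be the event that there is a particle $x_k$ within $\delta/4$ of each $p_k$. Lemma~\ref{price} gives $-\log G(\cE)\le Cn\log n\le C\mu|\log\eps|/\alpha$.

\medskip
{\bf Step 1.} {\it The ring is locked.}
Put the stress $1$ on the edges $(k,k+2)$, and the stress
$$
\omega:=\frac{1-\cos(2\pi/n)}{1+\cos(\pi/n)}\sim\frac{\pi^2}{n^2}
$$
on the edges $(k,k+1)$. A direct computation shows that the total force on $p_k$ is $4\omega p_k$, which is normal to the sphere.

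Let $O(t)$ be the rotation such that $O^{-1}x_0=p_0$, and such that $O^{-1}x_1$ lies in the half-plane bounded by $\R p_0$ and containing $p_1$. Set $u_k:=O^{-1}x_k-p_k$ and $U:=\max_k|u_k|$. These quantities are continuous while $U$ is small, and $U(0)\le Cn\delta$.

As in Lemma~\ref{lock}, $g_{ij}(u)\ge-\delta-2U^2$ on all edges. Moreover $p_k\cdot u_k=-|u_k|^2/2$, so that
$$
\sum\omega_{ij}g_{ij}(u)=4\omega\sum_kp_k\cdot u_k\le0\,.
$$
Hence the numbers $|g_{ij}(u)|$ and the normal components of the $u_k$ are at most $S:=Cn^3(\delta+U^2)$.

On each triangle $(k,k+1,k+2)$, the displacement $u$ therefore agrees up to $O(S)$ with an infinitesimal rotation $p\mapsto\Omega_k\times p$. Comparing on common edges gives $|\Omega_{k+1}-\Omega_k|\le CS$, and the choice of $O$ gives $|\Omega_0|\le CS$. It follows that $U\le CnRS\le Cn^5(\delta+U^2)$. By continuity, $U(t)\le Cn^5\delta$ for all $t$.

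\medskip
{\bf Step 2.} {\it A hemisphere is transported.}
Each point of the equator is within distance $0.6$ of some $p_k$. Let $\mathcal H_\eps(t)$ be the image of the northern hemisphere by $O(t)$. By Step 1, no particle outside the ring ever crosses $\partial\mathcal H_\eps(t)$.

Return to the unit sphere, and let $m_\eps(t)$ be the part of the empirical density carried by the particles of $\mathcal H_\eps(t)$ which are not in the ring. This is a fixed set of particles. So $m_\eps$ satisfies the continuity equation with the corresponding part of the momentum, and it is weakly equicontinuous in time by the bound on the energy. Along a subsequence, $m_\eps(t)$ converges for every $t\in[0,T]$.

If $\mathcal H(t)$ is a limit point of the hemispheres $\mathcal H_\eps(t)$, this limit is $\rho\indc_{\mathcal H(t)}$, because the ring contains $2n=o(N)$ particles. As $\rho>0$, the limit point is unique. By the Cauchy-Schwarz inequality and the bound on the energy, a set of particles of small mass carries a small momentum. Hence the corresponding momentum converges to $\rho u\indc_{\mathcal H(t)}$, and
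$$
\partial_t(\rho\indc_{\mathcal H})+\operatorname{div}(\rho u\indc_{\mathcal H})=0\,.
$$
Since $u$ is smooth, $\mathcal H(t)$ is the image of the northern hemisphere by the flow of $u$. Its boundary is a great circle, which proves Theorem~\ref{sphere}. \qed

\begin{thebibliography}{99}

\bibitem{Al} R. K. Alexander, {\it The infinite hard-sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.

\bibitem{BGSR} T. Bodineau, I. Gallagher, L. Saint-Raymond, From hard sphere dynamics to the Stokes-Fourier equations: an $L^2$ analysis of the Boltzmann-Grad limit, {\it Ann. PDE} {\bf 3} (2017); arXiv:1511.03057.

\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, Long-time correlations for a hard-sphere gas at equilibrium, {\it Comm. Pure Appl. Math.} {\bf 76} (2023); arXiv:2012.03813.

\bibitem{Bo} K. B\"or\"oczky, \"Uber stabile Kreis- und Kugelsysteme, {\it Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} {\bf 7} (1964), 79--82.

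\bibitem{Ca} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, {\it Comm. Pure Appl. Math.} {\bf 33} (1980), 651--666.

\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, {\it The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{Co} R. Connelly, Rigidity of packings, {\it European J. Combin.} {\bf 29} (2008), 1862--1871.

\bibitem{DHM1} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

\bibitem{DHM2} Y. Deng, Z. Hani, X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

\bibitem{DC} R. C. Dennis, E. I. Corwin, Dionysian hard sphere packings are mechanically stable at vanishingly low densities, {\it Phys. Rev. Lett.} {\bf 128} (2022); arXiv:2006.11415.

\bibitem{FFL} J. Fritz, T. Funaki, J. L. Lebowitz, Stationary states of random Hamiltonian systems, {\it Probab. Theory Related Fields} {\bf 99} (1994), 211--236.

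\bibitem{Ka} M. Kahle, Sparse locally-jammed disk packings, {\it Ann. Comb.} {\bf 16} (2012), 773--780.

\bibitem{La} O. E. Lanford, Time evolution of large classical systems, {\it Lecture Notes in Physics} {\bf 38}, Springer, 1975, 1--111.

\bibitem{LO} C. Liverani, S. Olla, Ergodicity in infinite Hamiltonian systems with conservative noise, {\it Probab. Theory Related Fields} {\bf 106} (1996), 401--445.

\bibitem{Mo} C. B. Morrey, On the derivation of the equations of hydrodynamics from statistical mechanics, {\it Comm. Pure Appl. Math.} {\bf 8} (1955), 279--326.

\bibitem{OVY} S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, {\it Comm. Math. Phys.} {\bf 155} (1993), 523--560.

\bibitem{PU} S. Poghosyan, D. Ueltschi, Abstract cluster expansion with applications to statistical mechanical systems, {\it J. Math. Phys.} {\bf 50} (2009), 053509.

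\bibitem{RW} B. Roth, W. Whiteley, Tensegrity frameworks, {\it Trans. Amer. Math. Soc.} {\bf 265} (1981), 419--446.

\bibitem{Ru} D. Ruelle, {\it Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem{Sp} H. Spohn, {\it Large Scale Dynamics of Interacting Particles}, Springer, 1991.

\bibitem{St} K. Stephenson, {\it Introduction to Circle Packing}, Cambridge University Press, 2005.

\bibitem{TS} S. Torquato, F. H. Stillinger, Toward the jamming threshold of sphere packings: tunneled crystals, {\it J. Appl. Phys.} {\bf 102} (2007); arXiv:0707.4263.

\bibitem{Ya} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg-Landau models, {\it Lett. Math. Phys.} {\bf 22} (1991), 63--80.

\end{thebibliography}

\end{document}
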